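# Partial MDS Codes with Two Local Parities: The Field Size Exponent Grows with the Number of Local Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Partial MDS (PMDS) codes correct every erasure pattern that their locality permits, but all general constructions need very large fields. For $\mu$ local groups of length $n$ with $r$ local parities each, the known lower bound on the field size has exponent at most $r+1$ in $n$. We show that $r$ does not limit the exponent. For every fixed $\mu$ and every $r\ge2$, PMDS codes with a moderate number of global parities need a field of size $n^{\mu-o(1)}$. A number $n^{o(1)}$ of global parities is already enough. When $\mu$ grows, we obtain the bound $n^{\Omega(\log\log n)}$ for codes with two local parities and rate tending to one. The results hold in every characteristic and apply to the row-wise constructions of PMDS codes with local regeneration.

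## I. Introduction

A distributed storage system protects its data by spreading a codeword over many nodes. Maximum distance separable (MDS) codes do this with the least redundancy, but replacing one node is expensive. Regenerating codes [1], [2] reduce the traffic caused by a repair. Locally repairable codes [3] reduce the number of nodes involved, by dividing the nodes into local groups with parities of their own.

The most reliable locally repairable codes are the *partial MDS* (PMDS) or *maximally recoverable* codes [4], [5]. Such a code has $\mu$ groups of length $n$. It corrects $r$ erasures in every group together with $s$ further erasures anywhere. Holzbaur, Puchinger, Yaakobi and Wachter-Zeh [6] combined this property with bandwidth-optimal local repair, which is nontrivial only for $r\ge2$. They compared their constructions by field size and asked for lower bounds against which to measure them.

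Much work has gone into reducing the field size. It is linear in the length for $s=2$ [7], and further constructions appear in [8], [9]. For most parameters the best codes come from linearized Reed–Solomon codes [10]–[12], with field size
$$O(\max\{\mu,n\})^{\min\{s,\,n-r\}}.$$
Systems used in practice have few groups [13]. For this case, constructions with exponent $s+(\mu-1)r-\lceil s/\mu\rceil$ are given in [14], [15]. In all of these general constructions the exponent grows with $s$.

Far less is known about what is necessary. Gopi, Guruswami and Yekhanin [7] proved that, for constant $r$ and $s\geq 2$,
$$q=\Omega_{r,s}\big(\mu n^{1+\alpha}\big),\qquad \alpha=\frac{\min\{r,\ s-2\lceil s/\mu\rceil\}}{\lceil s/\mu\rceil}.\tag{1}$$
This is still the bound reported in the recent survey [13]. Its exponent in $n$ is at most $\min\{r+1,\mu-1\}$. The limit $r+1$ reflects the method, which counts the $\binom n{r+1}$ smallest erasure patterns that one group cannot correct alone. Thus (1) leaves open whether PMDS codes with $r=2$ exist over fields of size $O(\mu n^3)$ for all $s$. For two groups it does not even exclude linear field size, as noted in [7].

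Our proof builds on three earlier ideas. Random hyperplanes and the second moment method are the main tools of [7]. The principle that long arcs are scarce, because large point sets contain many dependent tuples, underlies the counting results in [16]–[18]. Conditioning on a few variables to make the others nearly independent is a device from [19], [20]. The new ingredient is a way to accumulate entropy from one local group to the next.

### A. Contributions and Outline

In Section III we study random arcs, that is, random lists of points in general position. We prove two facts about a long exchangeable arc. First, its entropy per point is at most about $\log q$. Second, the span of many of its points has nearly as much entropy as the points themselves.

In Section IV we apply these facts to PMDS codes. We erase random positions in one group after another. The erasures in one group randomize the parity-check columns of the next. The two local parities of that group ensure that its columns also identify their own positions. Each group therefore contributes about $\log n$ of new entropy per column, while the total cannot exceed about $\log q$. For fixed $\mu\ge2$ and $2\le r\le n/2$ this gives
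$$q\ge n^{\mu-o(1)}\qquad\text{whenever}\qquad e^{(\log n)^{3/4}}\le s\le (n-r)/2.$$
For any number of groups, code dimension $k\ge2(n-r)$ and $s\ge\sqrt n$, it gives
$$q\ge n^{\Omega(\min\{k/(n-r),\ \log\log n\})}.$$
In particular, there is no function $f$ such that fields of size $(\mu n)^{f(r)}$ always suffice.

Section V compares the bounds and states the consequence for array codes. Our results do not cover $r=1$ or constant $s$, and they do not match the known upper bounds.

## II. Preliminaries

### A. Notation

Logarithms are natural unless a base is shown. The points of $\mathbb P^{D-1}$ are the one-dimensional subspaces of $\mathbb F_q^D$, and $\langle\cdot\rangle$ denotes linear span. If $\nu$ is a distribution on $\mathbb P^{D-1}$ and $F$ is a subspace, then $\nu(F)$ is the total mass of the points in $F$. A *circuit* is a minimal linearly dependent list of points. Table I relates our code parameters to those in the literature.

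**Table I.** Notation for the code parameters.

| Description | [7], [13] | [6] and this work |
|---|---|---|
| Number of local groups | $g$ | $\mu$ |
| Length of a local group | $r$ | $n$ |
| Local parities per group | $a$ | $r$ |
| Global parities | $h$ | $s$ |

### B. Definitions

**Definition 1 (PMDS code).** Let $\mu\ge2$, $1\le r<n$ and $1\le s\le(\mu-1)(n-r)$. Consider a linear code $\mathcal C\subset\mathbb F_q^{\mu n}$ of dimension $k=\mu(n-r)-s$ whose positions are divided into $\mu$ groups of size $n$. It is a $\mathsf{PMDS}(\mu,n,r,s)$ code if

- its restriction to each group is an $[n,n-r]$ MDS code, and
- puncturing any $r$ positions in each group leaves an MDS code of distance $s+1$.

**Definition 2 (Arc).** A list of points of $\mathbb P^{D-1}$ is an *arc* if every sublist with at most $D$ entries is linearly independent. For a distribution $\nu$, let $\operatorname{fail}_M(\nu)$ be the probability that $M$ independent samples from $\nu$ do not form an arc.

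**Definition 3 (Resampling).** For a list of points $I$, the *class* of $x$ modulo $I$ is
$$[x]_I=\{x':\langle x',I\rangle=\langle x,I\rangle\}.$$
To *resample $x$ modulo $I$* is to draw $x'$ from $\nu$ conditioned on $[x]_I$.

If $x$ has law $\nu$, then $(x,x')$ and $(x',x)$ have the same law. Enlarging $I$ merges classes, so it can only increase the probability that $x'\ne x$.

### C. Entropy

We write $H$ for Shannon entropy and use two standard inequalities [21]. Pinsker's inequality bounds total variation distance by $\sqrt{\mathrm{KL}/2}$, where $\mathrm{KL}$ is the relative entropy. Fano's inequality is used in list form. Suppose $X$ takes at most $B$ values and $Y$ determines a list of at most $A$ values that contains $X$ except with probability $\delta$. Then
$$H(X\mid Y)\le\log2+\log A+\delta\log B.$$

## III. The Entropy of Random Arcs

We first study distributions whose independent samples usually form an arc. We then transfer the results to exchangeable arcs.

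### A. Resampling rarely moves a point

The first lemma rests on a counting argument. A point that can often move in random directions has many different trajectories. General position forces these trajectories to have different endpoints.

**Lemma 1.** Let $\nu$ be a distribution on $\mathbb P^{u-1}$ and let $L\subset\mathbb P^{u-1}$. Let $K\ge1$ and let $i,p,M$ be positive integers with
$$2ip\le u\le M,\qquad (K\sqrt M)^p\ge Mq|L|.$$
Draw an $i$-tuple $I$ and a point $x$ independently from $\nu$, and resample $x$ modulo $I$ to get $x'$. Call $(x,x')$ a *jump* if $x\ne x'$, both points lie in $L$, and both have mass at most $\nu([x]_I)/K$. Then the probability $\alpha$ of a jump satisfies
$$\alpha\le u/\sqrt M+\operatorname{fail}_M(\nu).$$

*Proof:* Put $J=\lfloor M/i\rfloor$ and $\theta=M^{-1/2}$. Draw $i$-tuples $I_1,\dots,I_J$ and a starting point $x_0$ independently from $\nu$. Step $\tau$ is *active* with probability $\theta$, independently of everything else. In an active step we resample the current point modulo $I_\tau$ and move to the new point if the pair is a jump. In all other cases we stay.

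The jump condition is symmetric in the two points. Hence the current point always has law $\nu$, whatever the tuples are. The expected number of jumps is therefore $J\theta\alpha$.

Now fix $x_0$, and fix tuples whose $iJ$ points form an arc. Choose a vector representing $x_0$. A jump at step $\tau$ can be realized by adding a nonzero vector of $\langle I_\tau\rangle$ to the current vector, and we fix a rule for doing so.

After $p$ jumps, the total displacement is a combination of at most $ip\le u/2$ points of the arc. Such a representation is unique. So the vector reached at the $p$-th jump determines the trajectory up to that time. This vector represents a point of $L$, so there are at most $q|L|$ such trajectories. Each has probability at most $(\theta/K)^p$. The probability of making $p$ or more jumps is thus at most $q|L|(\theta/K)^p\le1/M$.

If the tuples do not form an arc, we bound the number of jumps by the number of active steps. Altogether,
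$$J\theta\alpha\le(p-1)+J/M+J\theta\operatorname{fail}_M(\nu).$$
Since $M/(2i)\le J\le M$, the claim follows. ∎

### B. The support is small

Next we show that such a distribution is essentially supported on not many more than $q$ points. We begin with uniform distributions.

**Lemma 2.** Let $b\ge1$, $u\ge32b^2$ and $M\ge2^{12u}$ be integers with $q\le M^b$. Let $\nu$ be uniform on $L\subset\mathbb P^{u-1}$. If $\operatorname{fail}_M(\nu)\le2^{-5u}$, then $|L|\le2^{5u}q$.

*Proof:* Suppose $|L|>2^{5u}q$, and put $\eta=2^{-4u}$. We will find a circuit among $M$ samples with probability greater than $2^{-5u}$.

*Step 1: Small spans have small mass.* For $1\le i\le2b$, apply Lemma 1 with $K=\eta|L|/q\ge2$ and $p=8b$. Its hypotheses hold because $2ip\le 32b^2$ and
$$(K\sqrt M)^p\ge KM^2q^2=\eta M\cdot Mq|L|\ge Mq|L|.$$
If $\nu([x]_I)\ge\eta/q$, the class contains at least two points of $L$, so resampling gives a jump with probability at least $1/2$. Hence
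$$\Pr\big[\nu([x]_I)\ge\eta/q\big]\le2\big(u/\sqrt M+2^{-5u}\big)\le\eta.$$
This also holds for $i=0$, when the class is a single point.

Let $X_1,\dots,X_l$ be independent samples, with $l\le2b$. If they are linearly independent, the points of their span are partitioned by the classes $[X_a]_{(X_1,\dots,X_{a-1})}$ for $a\le l$. Therefore
$$\mathbb E\Big[\mathbf 1\{X_1,\dots,X_l\text{ lin. indep.}\}\,\min\{1,\,2q\,\nu(\langle X_1,\dots,X_l\rangle)\}\Big]\le3l\eta.\tag{2}$$

*Step 2: Sampling inside a hyperplane gives a long circuit.* Let $f$ be a uniformly random linear functional on $\mathbb F_q^u$. It vanishes at each point with probability $1/q$, and these events are pairwise independent. Call $f$ *good* if $|\nu(\ker f)-1/q|\le1/(2q)$. By Chebyshev's inequality, $f$ is good with probability at least $1-4q/|L|\ge1/2$. A good $f$ is nonzero.

If $f$ is good, draw $Y_1,\dots,Y_u$ independently from $\nu$ conditioned on $\ker f$. Otherwise abort. Write $\Pr^*[\mathcal A]$ for the probability that the experiment does not abort and $\mathcal A$ occurs. Under $\Pr^*$, the tuple $(Y_1,\dots,Y_l)$ has a density $\rho_l$ with respect to $\nu^{\otimes l}$, and
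$$\rho_l(y)\le(2q)^l\,\Pr_f[f\text{ vanishes on }y]=(2q)^l\,q^{-\dim\langle y\rangle}.\tag{3}$$

Given a good $f$ and $Y_1,\dots,Y_l$, the point $Y_{l+1}$ lies in their span with probability at most $\min\{1,2q\,\nu(\langle Y_1,\dots,Y_l\rangle)\}$. By (2) and (3), for $l\le2b$,
$$\Pr{}^*\big[(Y_1,\dots,Y_{l+1})\text{ is a circuit}\big]\le2^l\cdot3l\eta.$$
A union bound over sublists shows that a circuit of size at most $2b+1$ occurs with $\Pr^*$-probability at most $3u4^u\eta\le1/4$.

On the other hand, the $u$ points lie in a hyperplane, so they always contain a circuit. By symmetry there is an integer $d$ with $2b+2\le d\le u$ and
$$\Pr{}^*\big[(Y_1,\dots,Y_d)\text{ is a circuit}\big]\ge2^{-u-2}.$$

*Step 3: Independent samples contain such a circuit.* Define $\phi(y)=\rho_d(y)\mathbf 1\{y\text{ is a circuit}\}$. Its mean $\bar\phi$ under $\nu^{\otimes d}$ is at least $2^{-u-2}$, and $\phi\le2^uq$ by (3). Also by (3), if we fix a linearly independent proper sublist of the arguments and average $\phi$ over the others, the result is at most $2^u$.

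From $M$ independent samples form $d$ disjoint blocks of size $M'=\lfloor M/u\rfloor\ge\sqrt M$. Let $\Phi$ be the average of $\phi$ over the $(M')^d\ge q$ tuples that take one point from each block.

Two different tuples share a proper sublist, which is linearly independent whenever the first tuple is a circuit. So the expected product of their $\phi$-values is at most $2^u\bar\phi$. For equal tuples it is at most $2^uq\bar\phi$. Hence $\mathbb E\Phi^2\le2^{u+1}\bar\phi$, and
$$\operatorname{fail}_M(\nu)\ge\Pr[\Phi>0]\ge\frac{\bar\phi^2}{\mathbb E\Phi^2}\ge2^{-2u-3}>2^{-5u}.$$
This is a contradiction. ∎

For the rest of this section, $b\ge1$ is an integer and $u=300b^2$.

**Lemma 3.** Let $M\ge2^{40u}$ and $q\le M^b$. For a distribution $\nu$ on $\mathbb P^{u-1}$, put
$$\beta=3M^{-1/3}+2^{6u}\operatorname{fail}_M(\nu).$$

1. The entropy satisfies $H(\nu)\le\log(2qM^{1/3})+\beta u\log q$.
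2. If $x$ and $v$ are independent samples, then resampling $x$ modulo $v$ changes $x$ with probability at most $\beta$.

*Proof:* We may assume $\operatorname{fail}_M(\nu)\le2^{-6u}$, since otherwise $\beta>1$ and both claims are trivial.

The points of mass below $q^{-u}/M$ have total mass at most $1/M$. Divide the others into at most $1+\log_2(Mq^u)\le M^{1/7}$ layers, so that masses within a layer differ by a factor of at most two.

Consider a layer $L'$ with $\nu(L')\ge M^{-1/2}$. Accept a sample $x\in L'$ with probability $\min_{y\in L'}\nu(y)/\nu(x)$, and reject all samples outside $L'$. The accepted samples are independent and uniform on $L'$. Out of $M$ samples, at least $M_1=\lceil M^{1/3}\rceil$ are accepted with probability at least $1/2$. So the uniform distribution on $L'$ has $\operatorname{fail}_{M_1}\le2^{-5u}$. Lemma 2, with $M_1$ and $3b$ in place of $M$ and $b$, gives $|L'|\le2^{5u}q$.

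Let $L$ be the union of these layers. Then
$$|L|\le M^{1/7}2^{5u}q\le qM^{1/3},\qquad 1-\nu(L)\le M^{-1}+M^{1/7-1/2}\le M^{-1/3}.$$
The first claim follows from Fano's inequality.

For the second, apply Lemma 1 with $K=1$, $i=1$ and $p=8b$. A change that is not a jump has an endpoint outside $L$. So the probability of a change is at most
$$2M^{-1/3}+u/\sqrt M+\operatorname{fail}_M(\nu)\le\beta.$$
∎

### C. A span determines its points

We now pass to spaces of larger dimension.

**Lemma 4.** Let $M\ge2^{40u}$, $q\le M^b$ and $u\le D\le M$. For a distribution $\nu$ on $\mathbb P^{D-1}$, put
$$\beta=3M^{-1/3}+2^{6u}\operatorname{fail}_{2M}(\nu).$$
Let $X_1,\dots,X_j$ be independent samples, with $j\le D-u+2$. Except with probability $3D^2\beta$, they form the unique projective basis of their span that maximizes the product of the masses.

*Proof:* Let $S$ consist of $D-u+1$ independent samples. Resample a further sample $x$ modulo $S$ to get $x'$. Suppose that $(x,S)$ is linearly independent and $x'\ne x$. The expansion of $x'$ in $(x,S)$ then has a nonzero coefficient at some $v\in S$. So $x$ and $x'$ remain distinct in the quotient by $C=S\setminus\{v\}$, which has dimension $u$.

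Let $\nu_C$ be the image in this quotient of $\nu$ conditioned on lying outside $\langle C\rangle$. Given $C$, and given that $x$ and $v$ lie outside $\langle C\rangle$, their images are independent samples from $\nu_C$. When $(x,S)$ is linearly independent, the image of $x'$ is obtained by resampling the image of $x$ modulo that of $v$.

If $C$ together with $M$ further samples is an arc, then the images of these samples form an arc. Hence
$$\mathbb E_C\operatorname{fail}_M(\nu_C)\le\operatorname{fail}_{2M}(\nu),$$
where we count the failure probability as $1$ if $C$ is dependent or $\nu(\langle C\rangle)=1$. Lemma 3 and a union bound over $v$ now give
$$\Pr[x'\ne x]\le\operatorname{fail}_{2M}(\nu)+(D-u+1)\beta\le D\beta.$$
The same bound holds when $S$ has fewer points.

Call $X_a$ *dominant* if it carries more than half the mass of its class modulo the other $j-1$ points. If it is not dominant, resampling changes it with probability at least $1/2$. So, except with probability $2jD\beta+\beta\le3D^2\beta$, the points $X_1,\dots,X_j$ are linearly independent and all dominant.

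In that case, let $X_1',\dots,X_j'$ be any projective basis of the same span. The change-of-basis matrix is nonsingular. After reordering, each $X'_a$ therefore has a nonzero coefficient at $X_a$, and so lies in the class of $X_a$ modulo the other points. Thus $\nu(X_a')\le\nu(X_a)$, with equality only if $X'_a=X_a$. ∎

### D. Exchangeable arcs

A random list is *exchangeable* if its law is invariant under permutations. The following theorem is the only result of this section needed later.

**Theorem 1.** Let $b\ge1$, $u=300b^2$ and $m\ge2^{6u}$ be integers with $q\le m^b$. Let $u\le D\le m$ and $T\ge m^{50}$. Suppose $(Z_1,\dots,Z_T)$ is exchangeable, is always an arc in $\mathbb P^{D-1}$, and has entropy at least $Tw$.

1. For $1\le j\le D-u+2$,
$$H(\langle Z_1,\dots,Z_j\rangle)\ge j(w-\log j-3).$$
2. If $D=u$, then $w\le\log q+6\log m$.

*Proof:* Let $h_l=H(Z_{l+1}\mid Z_1,\dots,Z_l)$. By exchangeability this sequence is nonincreasing, and $h_0\le D\log q\le m^2$. Since $Tw\le lh_0+Th_l$, we have
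$$h_l\ge w-1\qquad\text{for all }l\le2m^{44}.\tag{4}$$

Put $M=m^{15}$. Among the $m^{29}$ indices $\tau=0,2M,\dots,2M(m^{29}-1)$, one satisfies $h_\tau-h_{\tau+2M}\le m^{-27}$. Fix such a $\tau$ and let $R=(Z_1,\dots,Z_\tau)$.

Given $R$, all later points have the same law $\nu_R$. The relative entropy of the next $2M$ points with respect to $\nu_R^{\otimes2M}$, averaged over $R$, equals
$$2Mh_\tau-\sum_{l=0}^{2M-1}h_{\tau+l}\le2m^{-12}.$$
By Pinsker's inequality and concavity, the two laws have average total variation distance at most $m^{-6}$. The actual points always form an arc, so
$$\mathbb E\operatorname{fail}_{2M}(\nu_R)\le m^{-6}.$$
Consequently, the quantities $\beta$ in Lemmas 3 and 4, applied to $\nu_R$, have mean at most $4m^{-5}$.

For the first claim, let $V=\langle Z_{\tau+1},\dots,Z_{\tau+j}\rangle$. From $R$ and $V$, compute a projective basis of $V$ that maximizes the product of the $\nu_R$-masses. By Lemma 4, this recovers the set $\{Z_{\tau+1},\dots,Z_{\tau+j}\}$ except with probability $12m^{-3}+m^{-6}\le13m^{-3}$. Fano's inequality gives
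$$H(Z_{\tau+1},\dots,Z_{\tau+j}\mid R,V)\le\log2+\log j!+13m^{-3}\cdot jm^2\le j\log j+2j.$$
Together with (4), this yields
$$H(V)\ge H(V\mid R)\ge j(w-\log j-3).$$
By exchangeability, $V$ has the same law as $\langle Z_1,\dots,Z_j\rangle$.

For the second claim, (4) and Lemma 3 give
$$w-1\le h_\tau=\mathbb EH(\nu_R)\le\log(2qm^5)+4m^{-3}.$$
Hence $w\le\log q+6\log m$. ∎

## IV. A Lower Bound on the Field Size of PMDS Codes

### A. Reduction to two local parities

We first keep only the part of the code that the argument needs. It consists of one pool of positions without local parities and $t-1$ groups with two local parities each.

**Lemma 5.** Let $\mathcal C$ be a $\mathsf{PMDS}(\mu,n,r,s)$ code of dimension $k$ with $r\ge2$. Let $t\ge2$, $d$ and $N$ be positive integers with
$$d\le s,\qquad N\le\min\{n-r,\ k-(t-1)(n-r)\}.$$
There are a $d$-dimensional space $G$, disjoint index sets $P_1,\dots,P_t$ of size $N$, vectors $g_a\in G$ for all indices $a$, and vectors $A_a\in\mathbb F_q^2$ for $a\notin P_1$, with the following properties. Write
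$$V(S)=\langle g_a:a\in S\rangle\quad\text{for }S\subset P_1,$$
$$V(S)=\Big\{\sum_{a\in S}c_ag_a:\sum_{a\in S}c_aA_a=0\Big\}\quad\text{for }S\subset P_l,\ l\ge2,\ |S|\ge2.$$

1. Any $d$ or fewer of the vectors $g_a$ are linearly independent. Within each $P_l$ with $l\ge2$, the vectors $A_a$ are nonzero and pairwise linearly independent.
2. Let $2\le i\le t$. Choose $S_l\subset P_l$ for $l<i$, with $|S_l|\ge2$ when $l\ge2$, such that
$$e=d-|S_1|-\sum_{2\le l<i}(|S_l|-2)\ge0.$$
Put $U=\sum_{l<i}V(S_l)$. Then $\dim G/U=e$. For every $l\ge i$, any $e$ of the vectors $g_a$ with $a\in P_l$ form a basis of $G/U$. Any $e+2$ of the vectors $(A_a,g_a)$ with $a\in P_l$ form a basis of $\mathbb F_q^2\oplus G/U$.

*Proof:* The code $\mathcal C$ has codimension $s$ in the direct sum of its local codes. It is therefore the kernel of a linear map $\sigma$ from that direct sum to $\mathbb F_q^s$. By Definition 1:

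> $(\ast)$ $\sigma$ is injective on the words supported on any set that has at least $r$ positions in each group and at most $\mu r+s$ positions in total.

Fix $r$ reference positions in each group. The remaining positions are information sets of the local codes, so $\sigma(c)=\sum_ac_ag_a$, where $a$ runs over the remaining positions.

Select $t-1$ groups and take $N$ remaining positions in each as $P_2,\dots,P_t$. The other groups have
$$(\mu-t+1)(n-r)=k+s-(t-1)(n-r)\ge N+s$$
remaining positions. Among these choose disjoint sets $P_1$ and $F$ of sizes $N$ and $s-d$. Let $G=\mathbb F_q^s/\langle g_a:a\in F\rangle$, and replace each $g_a$ by its image in $G$.

In each selected group, single out two of the reference positions. Let $A_a$ record the values at these two positions of the local codeword whose information part is the unit vector at $a$. A nonzero local codeword has weight at least $r+1$, so the $A_a$ are nonzero and pairwise linearly independent.

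The condition $\sum_{a\in S}c_aA_a=0$ says that the local codeword with information part $c$ vanishes at these two positions. Thus $V(S)$ is the image of the local codewords supported on $S$ and the other $r-2$ reference positions. This support has $r+(|S|-2)$ positions. The stated dimensions and independence properties are now instances of $(\ast)$, with $F$ included in the support. ∎

### B. Accumulating entropy across the groups

We can now prove the main result.

**Theorem 2.** There is an absolute constant $C$ for which the following holds. Let $\mathcal C$ be a $\mathsf{PMDS}(\mu,n,r,s)$ code of dimension $k$ over $\mathbb F_q$, with $r\ge2$. Let $t\ge2$ and $N$ be integers and let $0<\varepsilon\le1$. If
$$N\le\min\{n-r,\ k-(t-1)(n-r)\},\qquad s\ge N^\varepsilon,\qquad \log N\ge(C^t/\varepsilon)^3,$$
then
$$q\ge N^{t-\varepsilon}.$$

*Proof:* We may assume $q\le N^t$.

*Parameters.* Put
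$$\delta=\frac{\varepsilon}{t\,51^t},\qquad m=\lceil N^\delta\rceil,\qquad b=\lceil t/\delta\rceil,\qquad u=300b^2.$$
Then $q\le m^b$. For sufficiently large $C$, the hypothesis on $N$ gives $m\ge2^{6u}$, $m\le N^{2\delta}$ and $10t\le\varepsilon\log N$.

Set $m_t=m$ and $d_{t-1}=u-2$. For $i=t-1,\dots,1$, define
$$d_{i-1}=m_{i+1}^{50},\qquad m_i=d_{i-1}+2.$$
Then $d_0>d_1>\dots>d_{t-1}$, and
$$d_0\le m^{51^{t-1}}\le N^{2\varepsilon/(51t)}.\tag{5}$$
In particular $d_0\le s$ and $d_0\le N/2$. Apply Lemma 5 with $d=d_0$, and put
$$\lambda=\log(N/d_0)-5.$$

*Random erasures.* Choose independently a uniform subset $S_1\subset P_1$ of size $d_0-d_1$ and, for $2\le i\le t-1$, a uniform subset $S_i\subset P_i$ of size $d_{i-1}-d_i+2$. Let
$$U_i=V(S_1)+\dots+V(S_i),$$
so that $\dim G/U_i=d_i$. For $W\subset P_{i+1}$, consider the random space of linear relations
$$\mathcal R_i(W)=\Big\{c\in\mathbb F_q^W:\sum_{a\in W}c_ag_a\in U_i\Big\}.$$
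We prove by induction that, for $1\le i\le t-1$,
$$H(\mathcal R_i(W))\ge d_{i-1}\,i\lambda\qquad\text{for every }W\subset P_{i+1}\text{ with }|W|=d_{i-1}.\tag{6}$$

*The first group.* For $i=1$, the vectors $g_a$ with $a\in W$ form a basis of $G$. So $\mathcal R_1(W)$ determines $U_1$. By the first part of Lemma 5, $U_1$ determines $S_1$. Hence
$$H(\mathcal R_1(W))=\log\binom N{d_0-d_1}\ge(d_0-d_1)\log(N/d_0)\ge d_0\lambda.$$
The last step uses $d_1\le m_2$, $\log N\le m_2$ and $d_0=m_2^{50}$.

*An exchangeable arc from group $i$.* Let $2\le i\le t$ and assume (6) for $i-1$. If $i<t$, fix $W\subset P_{i+1}$ of size $d_{i-1}$. If $i=t$, fix any $W\subset P_t$ of that size. In both cases the vectors $g_a$ with $a\in W$ form a basis of $G/U_{i-1}$.

For $a\in P_i$, let $y_a\in\mathbb F_q^W$ be the coordinate vector of $g_a$ modulo $U_{i-1}$ in this basis. Define the random point
$$z_a=[A_a:y_a]\in\mathbb P^{D-1},\qquad D=d_{i-1}+2.$$
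By Lemma 5, these points always form an arc.

The point $z_a$ determines both $a$ and $y_a$. Indeed, its first two coordinates identify $a$, because the vectors $A_a$ are pairwise linearly independent. They then fix the scaling of the remaining coordinates.

Let $T=d_{i-2}=m_i^{50}$. Choose distinct indices $a_1,\dots,a_T\in P_i$ uniformly at random, independently of $U_{i-1}$, and set $Z_l=z_{a_l}$. The list $(Z_1,\dots,Z_T)$ is an exchangeable arc. It determines the indices and the relation space $\mathcal R_{i-1}(\{a_1,\dots,a_T\})$.

The indices have entropy at least $T\log(N/2)$. Given the indices, the relation space has entropy at least $T(i-1)\lambda$ by (6). Thus
$$H(Z_1,\dots,Z_T)\ge Tw_i,\qquad w_i=(i-1)\lambda+\log(N/2).\tag{7}$$
Since $u\le D\le m_i$ and $m_i\ge m$, Theorem 1 applies with $m_i$ in place of $m$.

*Passing to the next group.* Suppose $i<t$. Put $j=d_{i-1}-d_i+2=D-d_i$, which is at most $D-u+2$. We may take $S_i=\{a_1,\dots,a_j\}$.

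The span $\langle Z_1,\dots,Z_j\rangle$ projects onto the first two coordinates. Its intersection with $0\oplus\mathbb F_q^W$ is exactly $\mathcal R_i(W)$, which has codimension $d_i$ in $\mathbb F_q^W$. Given this intersection, the span is specified by a linear map
$$\mathbb F_q^2\to\mathbb F_q^W/\mathcal R_i(W),$$
so there are at most $q^{2d_i}$ possibilities for it. The first part of Theorem 1 now gives
$$
\begin{aligned}
H(\mathcal R_i(W))&\ge j(w_i-\log j-3)-2d_i\log q\\
&\ge d_{i-1}(w_i-\log d_0-3)-3td_i\log N\\
&\ge d_{i-1}(w_i-\log d_0-4)\\
&\ge d_{i-1}\,i\lambda.
\end{aligned}
$$
The second line uses $d_{i-1}-d_i\le j\le d_0$, together with $0\le w_i-\log d_0-3\le t\log N$ and $q\le N^t$. The third uses $d_i\le m_{i+1}$, $3t\log N\le m_{i+1}$ and $d_{i-1}=m_{i+1}^{50}$. This proves (6).

*The last group.* For $i=t$ we have $D=u$. The second part of Theorem 1, applied to (7), gives
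$$(t-1)\lambda+\log(N/2)\le\log q+6\log m.$$
Using (5) and the choice of parameters, we conclude that
$$\log q\ge t\log N-t\log d_0-5t-6\log m\ge(t-\varepsilon)\log N.$$
∎

For a fixed number of groups, every group contributes one to the exponent.

**Corollary 1.** Fix $\mu\ge2$ and let $n\to\infty$. If
$$2\le r\le n/2,\qquad e^{(\log n)^{3/4}}\le s\le(n-r)/2,$$
then every $\mathsf{PMDS}(\mu,n,r,s)$ code over $\mathbb F_q$ has $q\ge n^{\mu-o(1)}$.

*Proof:* Apply Theorem 2 with $t=\mu$, $N=\lfloor n/4\rfloor$ and $\varepsilon=(\log N)^{-1/4}$. We have $k-(\mu-1)(n-r)=n-r-s\ge N$. The other hypotheses hold for large $n$. ∎

Theorem 2 also allows the number of groups to grow.

**Corollary 2.** There is an absolute constant $c>0$ such that, for all sufficiently large $n$, every $\mathsf{PMDS}(\mu,n,r,s)$ code over $\mathbb F_q$ with $2\le r\le n/2$, $s\ge\sqrt n$ and $k\ge2(n-r)$ has
$$q\ge n^{c\min\{k/(n-r),\ \log\log n\}}.$$

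*Proof:* Apply Theorem 2 with $N=n-r$, $\varepsilon=1/2$ and
$$t=\min\{\lfloor k/(n-r)\rfloor,\ \lfloor c'\log\log n\rfloor\}.$$
For a sufficiently small absolute constant $c'>0$, all hypotheses hold. Hence $q\ge(n/2)^{t-1/2}$. ∎

For example, take $r=2$, $s=\lceil\sqrt n\rceil$ and $\mu=\lceil\log n\rceil$. The rate tends to one, and the field size must be superpolynomial in the length $\mu n$.

## V. Discussion and Comparison

Table II compares the bounds for fixed $\mu$ and fixed $r\ge2$ as $n\to\infty$. For $r=2$, the lower bound on the exponent was previously at most $3$, regardless of $\mu$. For $\mu=2$, it rises from $1$ to $2$.

**Table II.** Exponent of $n$ in the field size, for fixed $\mu$ and fixed $r\ge2$.

| Result | Type | Exponent | Global parities |
|---|---|---|---|
| [10]–[12] | Construction | $\min\{s,n-r\}$ | Any |
| [14], [15] | Construction | $s+(\mu-1)r-\lceil s/\mu\rceil$ | Constant |
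| [7] | Lower bound | At most $\min\{r+1,\mu-1\}$ | Constant |
| Corollary 1 | Lower bound | $\mu-o(1)$ | $e^{(\log n)^{3/4}}\le s\le(n-r)/2$ |

The bounds carry over to array codes that are built row by row.

**Corollary 3.** Suppose the codewords of an array code over $\mathbb F_q$ are matrices whose rows range independently over $\mathsf{PMDS}(\mu,n,r,s)$ codes. Then Theorem 2 and Corollaries 1 and 2 apply to $q$, whatever the subpacketization.

*Proof:* Apply them to any one row. ∎

The general construction of locally regenerating PMDS codes in [6] has this form, for every choice of universal PMDS family. The construction of globally regenerating codes in [6] has it as well. Substituting a better scalar PMDS family in these constructions therefore cannot make the field size polynomial for all parameters, even for $r=2$.

**Remark 1.** The second local parity is needed for (7). With one local parity we may normalize $A_a=1$. The point $[1:y_a]$ then determines $y_a$ but need not determine $a$, so the gain $\log(N/2)$ is lost.

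**Remark 2.** Some condition on the dimension is necessary in Theorem 2. If $k=n-r$, a Reed–Solomon code of length $\mu n$ is PMDS, so linear field size suffices. In general, for $s\ge n^{\Omega(1)}$ and $r\le n/2$, the theorem shows that the exponent is at least $t-o(1)$ for every fixed integer $t$ with $2\le t\le k/(n-r)$.

## VI. Conclusion

We have shown that the number of local parities does not control the field size of PMDS codes. With two local parities and $n^{o(1)}$ global parities, $\mu$ groups already force a field of size $n^{\mu-o(1)}$. A growing number of groups forces superpolynomial field size. The proof passes entropy from each local group to the next and compares the total with the entropy that a long arc can have.

Several questions remain open. A large gap separates the exponent $\mu$ from the exponents of the known constructions. The argument needs a second local parity, and it needs $s$ to grow with $n$. It would be of particular interest to remove either requirement for a fixed number of groups. Finally, Corollary 3 does not cover array codes whose rows are coupled. For those codes the natural question is a corresponding lower bound on the total size of a node.

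## References

[1] A. G. Dimakis, P. B. Godfrey, Y. Wu, M. J. Wainwright, and K. Ramchandran, "Network coding for distributed storage systems," *IEEE Trans. Inf. Theory*, 2010.

[2] M. Ye and A. Barg, "Explicit constructions of high-rate MDS array codes with optimal repair bandwidth," *IEEE Trans. Inf. Theory*, 2017.

[3] P. Gopalan, C. Huang, H. Simitci, and S. Yekhanin, "On the locality of codeword symbols," *IEEE Trans. Inf. Theory*, 2012.

[4] M. Blaum, J. L. Hafner, and S. Hetzler, "Partial-MDS codes and their application to RAID type of architectures," *IEEE Trans. Inf. Theory*, 2013.

[5] P. Gopalan, C. Huang, B. Jenkins, and S. Yekhanin, "Explicit maximally recoverable codes with locality," *IEEE Trans. Inf. Theory*, 2014.

[6] L. Holzbaur, S. Puchinger, E. Yaakobi, and A. Wachter-Zeh, "Partial MDS codes with regeneration," *IEEE Trans. Inf. Theory*, 2021.

[7] S. Gopi, V. Guruswami, and S. Yekhanin, "Maximally recoverable LRCs: A field size lower bound and constructions for few heavy parities," *IEEE Trans. Inf. Theory*, 2020. arXiv:1710.10322.

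[8] M. Blaum, J. S. Plank, M. Schwartz, and E. Yaakobi, "Construction of partial MDS and sector-disk codes with two global parity symbols," *IEEE Trans. Inf. Theory*, 2016.

[9] R. Gabrys, E. Yaakobi, M. Blaum, and P. H. Siegel, "Constructions of partial MDS codes over small fields," *IEEE Trans. Inf. Theory*, 2019.

[10] U. Martínez-Peñas and F. R. Kschischang, "Universal and dynamic locally repairable codes with maximal recoverability via sum-rank codes," *IEEE Trans. Inf. Theory*, 2019.

[11] H. Cai, Y. Miao, M. Schwartz, and X. Tang, "A construction of maximally recoverable codes with order-optimal field size," *IEEE Trans. Inf. Theory*, 2022. arXiv:2011.13606.

[12] S. Gopi and V. Guruswami, "Improved maximally recoverable LRCs using skew polynomials," *IEEE Trans. Inf. Theory*, 2022.

[13] J. Brakensiek and V. Guruswami, "Maximal recoverability: A nexus of coding theory," arXiv:2602.22042, 2026.

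[14] G. Hu and S. Yekhanin, "New constructions of SD and MR codes over small finite fields," in *Proc. IEEE ISIT*, 2016.

[15] M. Dhar and S. Gopi, "A construction of maximally recoverable LRCs for small number of local groups," arXiv:2212.12123.

[16] O. Roche-Newton and A. Warren, "Arcs in $\mathbb F_q^2$," *European J. Combin.*, 2022.

[17] K. Bhowmick and O. Roche-Newton, "Counting arcs in $\mathbb F_q^2$," *Discrete Comput. Geom.*, 2024.

[18] Y. Chen, X. Liu, J. Nie, and J. Zeng, "Random Turán and counting results for general position sets over finite fields," preprint, 2023.

[19] A. Montanari, "Estimating random variables from random sparse observations," *European Trans. Telecommun.*, 2008.

[20] P. Raghavendra and N. Tan, "Approximating CSPs with global cardinality constraints using SDP hierarchies," in *Proc. ACM-SIAM SODA*, 2012.

[21] T. M. Cover and J. A. Thomas, *Elements of Information Theory*, 2nd ed. Wiley, 2006.
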